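\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\vac}{\mathbf{1}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Db}{\overline{\mathbb{D}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{Unitary Vertex Operator Algebras on Riemann Surfaces of Genus Two and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
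\maketitle

\begin{abstract}
We study the partition and $n$-point functions of a vertex operator algebra $V$
on Riemann surfaces sewn from spheres and tori. Mason and Tuite proved that the
genus two partition function of a free bosonic or lattice theory is holomorphic
on the whole sewing domain. We prove this for every unitary $V$ and in every
genus, with no rationality, cofiniteness or growth assumption. Unitarity cannot
be omitted: for generic central charge $c<1$, the genus two series of the
Virasoro vertex operator algebra converges on no open set. We show that the
normalized partition functions of a unitary theory in the two genus two sewing
schemes agree near a two-tori degeneration. Together with a criterion of
Henriques and Tener, our estimates also prove the conjecture of Carpi,
Kawahigashi, Longo and Weiner that every unitary vertex operator algebra is
strongly local.
\end{abstract}

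\tableofcontents

\section{Introduction}
In \cite{MT1}--\cite{MT3}, Mason and Tuite construct the genus two partition
function of a vertex operator algebra (VOA) $V$ from genus one data in two ways.
The $\epsilon$-formalism sews two tori together. The $\rho$-formalism attaches a
handle to one torus and leads to the formal series
\begin{equation}\label{Zrho}
Z^{(2)}_{V,\rho}(\tau,w,\rho)=\sum_{n\ge0}\rho^n\sum_{u\in V_{[n]}}
Z^{(1)}_V(\bar u,u,w,\tau).
\end{equation}
Here $Z_V^{(1)}$ is a torus $2$-point function and $\bar u$ is dual to $u$ for
the Li--Zamolodchikov (LiZ) metric. For Heisenberg and lattice VOAs they evaluate
(\ref{Zrho}) in closed form \cite{MT3}. They deduce that it is holomorphic on the
sewing domain $\mathcal D^\rho$, and that the two formalisms agree after division
by the Heisenberg partition function. They expect holomorphy to hold far more
generally, and they ask for a general explanation of the agreement.

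\medskip
Later convergence theorems need a closed formula, a finiteness condition or an
operator-algebraic hypothesis. Tuite and Welby \cite{TW} treat Heisenberg and
lattice theories in every genus. Gui \cite{G} proved that sewing converges for
$C_2$-cofinite VOAs (see also \cite{GZ}), and Carpi and Codogni \cite{CC} identify
the normalized partition functions of holomorphic VOAs with Teichm\"uller modular
forms. Closest to this paper, Henriques and Tener \cite{HT3} attach bounded
operators to genus zero surfaces for any \emph{conformal net}, and deduce that
its character converges. This covers the unitary VOAs that come from nets, which
include the strongly rational ones by \cite{O}. That every unitary VOA comes from
a net is conjectured in \cite{CKLW} and \cite{HT4}. For a general unitary VOA, as
far as we know, even the convergence of the character has been open.

\medskip
Our main result (Theorem~\ref{main} and Corollary~\ref{maincor}) is the following.
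\begin{quote}
\emph{For every unitary VOA, the series (\ref{Zrho}) converges absolutely and
locally uniformly on all of $\mathcal D^\rho$. The same holds, in every genus, for
the partition and $n$-point functions of any sewing of spheres and tori along
disjoint discs.}
\end{quote}
The corresponding statement for all VOAs with nondegenerate LiZ metric is false
(Theorem~\ref{diverge}).

\medskip
Sections~\ref{S2} and \ref{S3} set up the geometry and the correlation functions.
The one substantial analytic input is the boundedness of the Virasoro operators
attached to annuli, due to Neretin \cite{N} and to Henriques and Tener \cite{HT1}.

Section~\ref{S4} contains the central estimate: two disjoint discs in the unit
disc define a bounded operator $H\otimes H\to H$, where $H$ is the Hilbert
completion of $V$. We enclose the discs in a dumbbell with a very thin neck. This
costs a constant that is independent of the weights of the inserted states. The
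norm then becomes a rational $4$-point function at a small cross-ratio. For states
of weight at most $N$, Bernstein's inequality shows that intermediate weights above
$\delta N$ are negligible, and an induction on $N$ follows. Two earlier ideas are
related to this. Diffeomorphism covariance is used to separate two regions in the
proof of the split property \cite{MTW}, and low weights control high weights in the
modular bootstrap \cite{HKS}. The step from a bounded operator to the convergence of
the character is also taken in \cite{HT3}.

In Section~\ref{S5} we deduce the main theorem, and in Section~\ref{S6} we give the
Virasoro counterexample. Section~\ref{S7} compares the two formalisms for every
unitary VOA (Theorem~\ref{compare}). In Section~\ref{S8} we let one disc touch the
unit circle. The resulting bound is a criterion of \cite{HT4}, and it shows that
\emph{every unitary VOA is strongly local} (Corollary~\ref{nets}). Section~\ref{S9}
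records what remains open.

\section{Riemann Surfaces from Sewing Spheres and Tori}\label{S2}
\subsection{Discs}
Let $\D$ be the open unit disc. A \emph{germ} is a univalent map $f$ from a
neighborhood of $0$ to a Riemann surface, and $f(0)$ is its \emph{centre}. We write
$z$ for the identity germ and $\iota$ for $1/z$. A \emph{disc} is a map univalent on
a neighborhood of $\Db$. It lies \emph{in} a set $W$ if $f(\Db)\subset W$, and discs
are \emph{disjoint} if their images of $\Db$ are. Disjoint discs have disjoint
\emph{enlargements} $f^+(z)=f(z/\varrho)$ when $\varrho<1$ is close to $1$. A
\emph{family} of germs or discs always depends holomorphically on finitely many
parameters. To \emph{sew} two discs $f,f'$ we remove their interiors and identify
$f(z)$ with $f'(1/z)$.

\begin{lemma}\label{dumbbell}
Let $f_1,f_2$ be disjoint discs in a connected open set $W\subset\widehat\C$. There
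are discs $F$ in $W$, with $f_1,f_2$ lying in $F(\D)$, such that $F(0)=f_1(0)$ and
$F(s)=f_2(0)$ for $s\in(0,1)$ arbitrarily close to $1$.
\end{lemma}
\pf Join the two closed discs by a smooth arc in $W$, and call the union $K$. Its
complement is simply connected. Level curves of the Riemann map of the complement
bound analytic Jordan domains $W_j$ that decrease to $K$, and $\overline W_j\subset W$
for large $j$. Let $F_j:\D\to W_j$ be conformal with $F_j(0)=f_1(0)$ and
$F_j(s_j)=f_2(0)$, $s_j>0$. If $s_j\not\to1$, a subsequence converges to a nonconstant
holomorphic map $\D\to K$ whose image contains both centres. That image is open and
connected, but the centres lie in different components of the interior of $K$. \qed

\subsection{The $\rho$-, $\epsilon$- and Schottky formalisms}
For $\tau$ in the upper half-plane $\mathbb H_1$, put $q=e^{2\pi i\tau}$ and
$\Lambda_\tau=2\pi i(\mathbb Z\tau+\mathbb Z)$. Let $D(q)$ be the least length of a
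nonzero vector of $\Lambda_\tau$. The $\rho$-formalism sews the discs $\rho^{1/2}z$
and $w+\rho^{1/2}z$ in $\C/\Lambda_\tau$. They are embedded and disjoint precisely
on\footnote{The bound by $D(q)$ is not in the displayed definition of
$\mathcal D^\rho$ in \cite{MT3}. It is imposed there through the condition
$r_a<\frac12D(q)$ on the sewing radii.}
\[
\mathcal D^\rho=\{(\tau,w,\rho):\ 0<2|\rho|^{1/2}<\min(D(q),|w-\lambda|)
\text{ for all }\lambda\in\Lambda_\tau\}.
\]
The $\epsilon$-formalism sews discs $\epsilon_az$ in $\C/\Lambda_{\tau_a}$ for
$a=1,2$, where $\epsilon_1\epsilon_2=\epsilon$. Its domain $\mathcal D^\epsilon$ is
given by $|\epsilon|<\frac14D(q_1)D(q_2)$. We write $F^\rho$ and $F^\epsilon$ for the
period maps to the Siegel upper half-space $\mathbb H_2$ \cite{MT1}. The genus $g$
Schottky formalism \cite{TW} sews the discs $w_{\pm a}+\rho_a^{1/2}z$, $1\le a\le g$,
in $\widehat\C$. Its domain $\mathfrak C_g$ is the set on which these are disjoint.

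\section{Unitary Vertex Operator Algebras}\label{S3}
\subsection{The LiZ metric and unitarity}
Let $V=\bigoplus_{n\ge0}V_n$ be a VOA with $V_0=\C\vac$ and $\dim V_n<\infty$. It has
conformal vector $\omega$, Virasoro modes $L_n$ and central charge $c$. The LiZ metric
$\langle\ ,\ \rangle$ is the invariant bilinear form with $\langle\vac,\vac\rangle=1$.
We call $V$ \emph{unitary} \cite{DL}, \cite{CKLW} if it has such a form and an
antilinear involutive automorphism $\theta$ for which $(u|v)=\langle\theta u,v\rangle$
is an inner product. \emph{Except in Section~\ref{S6}, $V$ is unitary.}

Let $H$ be the completion of $V$. Tensor products carry the Hilbert norm. A sum over
$b\in V_n$ runs over an orthonormal basis, and $\bar b=\theta b$ is the LiZ dual basis.
Put $V_{\le N}=\bigoplus_{n\le N}V_n$ and $d(N)=\dim V_{\le N}$.

\subsection{Genus zero correlators}
We recall some standard facts \cite{FHL}, \cite{Hu}. A germ
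$\phi=c_0\exp(\sum_{n>0}c_nz^{n+1}\partial_z)z$ acts on $V$ by
$U(\phi)=c_0^{L_0}\exp(\sum_{n>0}c_nL_n)$. This operator preserves each $V_{\le N}$,
and $U(\phi\circ\psi)=U(\phi)U(\psi)$. For a germ $f$ in $\C$ put
$Y(f,v)=Y(U(f-f(0))v,f(0))$. Huang's formula states that
$U(\phi)Y(f,v)U(\phi)^{-1}=Y(\phi\circ f,v)$ as series in $f(0)$.

For germs $f_\bullet=(f_1,\dots,f_n)$ with distinct centres, define
\[
\Pi(f_\bullet)(v_1\otimes\cdots\otimes v_n)=Y(f_1,v_1)\cdots Y(f_n,v_n)\vac
\in\prod_mV_m,\qquad
\cC(f_\bullet)(X)=\langle\vac,\Pi(f_\bullet)X\rangle,
\]
where matrix elements are continued as rational functions of the centres. If all
$v_i\in V_{\le N}$, the pole at $f_i(0)=f_j(0)$ has order at most $2N$. The correlator
$\cC$ is symmetric. It is unchanged when one M\"obius map is applied to all the germs,
so it makes sense for germs in $\widehat\C$. We have
$\cC(\iota,f_\bullet)(u\otimes X)=\langle u,\Pi(f_\bullet)X\rangle$.

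\begin{lemma}\label{compose}
Let $g$ be univalent on $\D$. If the centres of $\phi_\bullet$ lie in $\D$ and those of
$f_\bullet$ lie outside $g(\D)$, then
\[
\cC(g\circ\phi_\bullet,f_\bullet)(X\otimes X')=\sum_{m\ge0}
\cC(g,f_\bullet)\big((\Pi(\phi_\bullet)X)_m\otimes X'\big),
\]
where the subscript denotes the component of weight $m$.
\end{lemma}
\pf We may take $g(0)=0$. Replace $\phi_\bullet$ by $\lambda\phi_\bullet$, which
multiplies the $m$th term by $\lambda^m$. The left side is holomorphic on a punctured
disc $0<|\lambda|<R$ with $R>1$. By associativity and Huang's formula, the right side
is its Laurent series. \qed

We call $\bx=(f_\bullet,X)$ an \emph{insertion}, and identify $(f\circ\phi,v)$ with
$(f,U(\phi)v)$ when $\phi(0)=0$. We write $\bx\by$ for the union of two insertions and
put $F\bx=(F\circ f_\bullet,X)$. If $j$ is the reflection in a circle, the
\emph{mirror image} of $\bx$ is $\bx^*=(j(f_\bullet(\bar z)),\theta X)$. Since $\theta$
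is an antilinear automorphism, $\cC(\bx^*)=\overline{\cC(\bx)}$.

A \emph{round disc} is a set $W=m(\D)$ with $m$ a M\"obius map; half-planes are
included. For $\bx$ centred in $W$, put $\|\bx\|_W=\|\Pi(m^{-1}\circ f_\bullet)X\|$.
Reflect in $\partial W$, and let $\by$ be centred in the complementary round disc
$W^*$. Lemma~\ref{compose} with $g=m$ gives
\begin{equation}\label{RP}
\|\bx\|_W^2=\cC(\bx\bx^*),\qquad |\cC(\bx\by)|\le\|\bx\|_W\|\by\|_{W^*}.
\end{equation}
So $\|\bx\|_W$ is finite and independent of $m$, and $\Pi(m)$ is unitary when $m$ is an
automorphism of $\D$.

\subsection{Annuli}
The next theorem is a special case of the result of Henriques and Tener \cite{HT1},
following Neretin \cite{N}, that a unitary positive energy representation of the
Virasoro algebra integrates to a holomorphic representation of the semigroup of annuli
by bounded operators. See \cite[Section 4]{HT2} for the action of univalent maps.

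\begin{theorem}\label{annulus}
If $f$ is a disc with $f(0)=0$ and $f(\D)\subset\D$, then $U(f)$ extends to a bounded
operator on $H$. Its norm is locally bounded on families of discs in $\D$ with centre
$0$. \hfill$\square$
\end{theorem}
We need the case in which $f(\Db)$ touches the unit circle only in Section~\ref{S8}.

There are two immediate consequences. First, suppose that $F$ is univalent near the
closure of a round disc $W$ and maps $W$ into a round disc $W'$. Normalizing by M\"obius
maps and using Lemma~\ref{compose}, we get a constant $C$ such that
\begin{equation}\label{mono}
\|F\bx\|_{W'}\le C\|\bx\|_W\quad\text{for all }\bx\text{ centred in }W.
\end{equation}
If $F$ is M\"obius and $F(\overline W)\subset W'$, the normalized operator is $r^{L_0}$
with $r<1$, so $C=1$. Second, a germ $\psi$ with centre $0$ satisfies
$U(\psi)=U(\psi(\eta z))\eta^{-L_0}$, and $\psi(\eta z)$ is a disc in $\D$ for small
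$\eta$. Hence
\begin{equation}\label{germ}
\|U(\psi)|_{V_{\le N}}\|\le K^{N+1}\quad(N\ge0),
\end{equation}
with $K$ locally uniform in families.

\section{The Two-Disc Estimate}\label{S4}
\begin{theorem}\label{pants}
If $f_1,f_2$ are disjoint discs in $\D$, then $\Pi(f_1,f_2)$ extends to a bounded
operator $H\otimes H\to H$. Moreover $\Tr r^{L_0}<\infty$ for $0<r<1$.
\end{theorem}
After an automorphism of $\D$ we may assume that $f_1(0)=0$ and $f_2(0)>0$. We then
call $\Pi=\Pi(f_1,f_2)$ \emph{admissible}. Write $\|\Pi\|_{N,N'}$ for its norm on
$V_{\le N}\otimes V_{\le N'}$, which is finite by (\ref{RP}). Constants in this section
never depend on $N$ or $N'$.

\subsection{A four-point function}
Put
\[
\kappa(z)=\frac{1-z}{1+z},\qquad m_s(z)=\frac{s+z}{1+sz},\qquad P_s=\Pi(z,m_s)
\quad(0<s<1).
\]
The involution $\kappa$ maps $\D$ onto the right half-plane. We have
$\kappa\circ\iota=-\kappa$, and $\kappa\circ m_s=t\kappa$ with $t=\kappa(s)$. Define
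sesquilinear forms $A_b^\pm(u',u)=(u'|Y(\pm\kappa,b)u)$, and let
\[
E(M,N)=\sup\{|A_b^+(u',u)|:\ b\in V_{\le M},\ u,u'\in V_{\le N}\text{ unit vectors}\}.
\]
Then $E$ is finite, at least $1$, and nondecreasing in each variable. It also bounds
$A^-_b$, which is conjugate to $A_b^+$ by $(-1)^{L_0}$.

\begin{lemma}\label{coeff}
Let $N'\le N$ and let $X\in V_{\le N}\otimes V_{\le N'}$ be a unit vector. Then
$\|P_sX\|^2=\sum_{n\ge0}g_nt^n$ with $t=\kappa(s)$, where the $g_n$ satisfy the
following bounds.\\
(a) $|g_n|\le\dim V_n\,E(n,N)E(n,N')$.\\
(b) For each admissible $\Pi$ there is $K\ge1$, depending only on $\Pi$, such that
$|g_n|\le2^nK^{N+1}\|\Pi\|_{N,N'}^2$.
\end{lemma}
\pf By (\ref{RP}) for the right half-plane, $\|P_sX\|^2$ is the value at $t=\kappa(s)$
of the rational function
\[
G(t)=\cC(\kappa,t\kappa,-\kappa,-t\kappa)(X\otimes\theta X).
\]
Apply Lemma~\ref{compose} with $g=z$ and $\phi_\bullet=(t\kappa,-t\kappa)$. For $|t|<1$
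this gives
\begin{multline*}
\cC(\kappa,t\kappa,-\kappa,-t\kappa)(u\otimes v\otimes\theta u'\otimes\theta v')\\
=\sum_nt^n\sum_{b\in V_n}\cC(z,\kappa,-\kappa)(b\otimes u\otimes\theta u')\,
\cC(\iota,\kappa,-\kappa)(\bar b\otimes v\otimes\theta v').
\end{multline*}
Applying the M\"obius map $\kappa$ identifies the two factors with $A_b^+(u',u)$ and
$A^-_{\bar b}(v',v)$. Thus $g_n=\sum_{b\in V_n}(A^+_b\otimes A^-_{\bar b})(X,X)$, and
(a) follows.

The function $G$ is regular at $0$. It is regular at $\infty$ too, because scaling by
$1/t$ interchanges the roles of the two tensor factors. At $t=\pm1$ two pairs of centres
collide, giving poles of order at most $4N$. So $p(t)=(1-t^2)^{4N}G(t)$ is a polynomial
of degree at most $8N$.

Let $\Pi=\Pi(f_1,f_2)$ and $x=f_2(0)$. For $s\in[x/2,x]$ put $\lambda=s/x$. The germs
$\psi_1=f_1^{-1}\circ(z/\lambda)$ and $\psi_2=f_2^{-1}\circ(m_s/\lambda)$ have centre
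$0$, and
\[
P_s=\lambda^{L_0}\,\Pi\,(U(\psi_1)\otimes U(\psi_2)).
\]
Since $\lambda\le1$, (\ref{germ}) gives $|p(t)|\le G(t)\le K_1^{N+1}\|\Pi\|^2_{N,N'}$
on the interval $J=\kappa([x/2,x])$. Bernstein's inequality provides $K_J$ such that
every polynomial $p$ satisfies $\max_{|t|\le1/2}|p|\le K_J^{\deg p}\max_J|p|$. Hence
$|G(t)|\le K^{N+1}\|\Pi\|^2_{N,N'}$ for $|t|\le\frac12$, and Cauchy's estimate gives
(b). \qed

\subsection{Reduction to low weights}
\begin{proposition}\label{key}
Let $\Pi$ be admissible and $0<\delta\le1$. There is a constant $C$ such that, for all
$N'\le N$ and with $M=\lfloor\delta N\rfloor$,
\[
\|\Pi\|_{N,N'}^2\le C\,d(M)\,E(M,N)\,E(M,N').
\]
\end{proposition}
\pf Take $K$ from Lemma~\ref{coeff}(b). By Lemma~\ref{dumbbell} with $W=\D$, choose $F$
and $s$ so that $t=\kappa(s)$ satisfies $t\le\frac14$ and $K(2t)^\delta\le\frac12$. These
choices do not depend on $N$. The maps $\phi_1=F^{-1}\circ f_1$ and
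$\phi_2=m_s^{-1}\circ F^{-1}\circ f_2$ are discs in $\D$ with centre $0$. By
Theorem~\ref{annulus} and Lemma~\ref{compose},
\[
\Pi=U(F)\,P_s\,(U(\phi_1)\otimes U(\phi_2)).
\]
The three operators $U(\cdot)$ are bounded, and the last two preserve the weight
filtration. So $\|\Pi\|^2_{N,N'}\le C_1\|P_s\|^2_{N,N'}$.

Now use Lemma~\ref{coeff}(a) for $n\le M$ and (b) for $n>M$. As $M+1\ge\delta N$, we have
\[
K^{N+1}\sum_{n>M}(2t)^n\le2K\big(K(2t)^\delta\big)^N\le2^{1-N}K.
\]
Therefore
\[
\|\Pi\|^2_{N,N'}\le C_1d(M)E(M,N)E(M,N')+2^{1-N}KC_1\|\Pi\|_{N,N'}^2.
\]
For large $N$ the last term can be absorbed on the left. The finitely many remaining
pairs $(N,N')$ are covered by increasing $C$, since $d,E\ge1$. \qed

\subsection{Proof of Theorem~\ref{pants}}
We first bound $E$ and $d$ in terms of admissible operators. Let $0<r<1$. Choose
$\eta=\eta(r)<1$ so small that $\Pi_r=\Pi(r^2z,r\kappa(\eta z))$ is admissible. Scaling
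by $r$ gives
$A_b^+(u',u)=(r^{-L_0}u'\,|\,\Pi_r(r^{-L_0}u\otimes\eta^{-L_0}b))$. Hence
\begin{equation}\label{EPi}
E(M,N)\le r^{-2N}\eta^{-M}\|\Pi_r\|_{N,M}.
\end{equation}
Next, the discs $rz$ and $1/(rz)$ lie in the exterior of a small circle about $1$.
Mapping this exterior to $\D$ gives an admissible $\Pi'_r$ with
$(\vac|\Pi_r'(u\otimes v))=\langle r^{L_0}u,r^{L_0}v\rangle$. Evaluating on
$\sum_{n\le N}r^{2n}\sum_{b\in V_n}b\otimes\bar b$ gives
\begin{equation}\label{dPi}
\sum_{n\le N}r^{4n}\dim V_n\le\|\Pi_r'\|_{N,N}^2.
\end{equation}

Fix $\delta$ and put $M=\lfloor\delta N\rfloor$. By (\ref{EPi}) and
Proposition~\ref{key} with $N'=M$,
\[
E(M,N)^2\le Cr^{-4N}\eta^{-2M}d(M)E(M,N)E(M,M).
\]
Cancel one factor $E(M,N)$, and substitute the result in Proposition~\ref{key} with
$N'=N$. Put $a(N)=\log\max\{d(N),E(N,N)\}$. For every admissible $\Pi$ we obtain
\begin{equation}\label{rec}
\|\Pi\|_{N,N}^2\le C(\Pi,r,\delta)\,r^{-8N}\eta(r)^{-4M}e^{5a(M)}.
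\end{equation}

We use (\ref{rec}) twice. First take $r=\frac12$ and $\delta=\frac1{10}$, and apply it
to $\Pi_r$ and $\Pi'_r$. By (\ref{EPi}) and (\ref{dPi}) there is $K$ such that
\[
a(N)\le KN+5a(\lfloor N/10\rfloor)\quad(N\ge1).
\]
Since $a(0)=0$, induction gives $a(N)\le2KN$.

Now let $\Pi$, $r$ and $\delta$ be arbitrary. Then (\ref{rec}) gives
\[
\limsup_{N\to\infty}\frac1N\log\|\Pi\|^2_{N,N}
\le8\log\frac1r+\delta\Big(4\log\frac1{\eta(r)}+10K\Big).
\]
Let $\delta\to0$ and then $r\to1$. It follows that $\|\Pi\|_{N,N}\le e^{o(N)}$ for every
admissible $\Pi$. Apply this to $\Pi^+=\Pi(f_1^+,f_2^+)$. Since
$\Pi=\Pi^+(\varrho^{L_0}\otimes\varrho^{L_0})$, we get
\[
\|\Pi X\|\le\|X\|\sum_{m,n\ge0}\varrho^{m+n}\|\Pi^+\|_{m+n,m+n},
\]
and the sum is finite. Finally, (\ref{dPi}) now gives $\Tr r^{4L_0}\le\|\Pi_r'\|^2$. \qed

\section{Partition and $n$-Point Functions}\label{S5}
\subsection{Genus zero}
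\begin{proposition}\label{sphere}
If $f_1,\dots,f_n$ are disjoint discs in $\widehat\C$, then $\cC(f_\bullet)$ extends to a
bounded functional on $H^{\otimes n}$. Its norm is locally bounded in families.
\end{proposition}
\pf The case $n=1$ follows from Theorem~\ref{annulus}. For $n\ge2$,
Lemma~\ref{dumbbell} gives a disc $F$ that contains $f_1,f_2$ and is disjoint from the
others. By Lemma~\ref{compose},
\[
\cC(f_\bullet)=\cC(F,f_3,\dots,f_n)\circ
\big(\Pi(F^{-1}\circ f_1,F^{-1}\circ f_2)\otimes1\big).
\]
So boundedness follows from Theorem~\ref{pants} by induction.

In a family, the discs near $f_i$ have the form $f_i^+\circ\phi_i$ with $\phi_i$ near
$\varrho z$. Fix $r\in(\varrho,1)$. Then $\phi_i$ is the composite of the M\"obius map
$\phi_i(0)+rz$ and the disc $(\phi_i-\phi_i(0))/r$, which has centre $0$. The first acts
by a contraction. The second acts with locally bounded norm, by Theorem~\ref{annulus}.
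\qed

Taking one of the discs to be $\iota$, we see that $\Pi(f_\bullet)$ is bounded for any
number of disjoint discs in $\D$.

\subsection{Genus one}
Let $\phi$ be a disc in $\D$, and let $g_\bullet$ be germs with distinct centres in
$\D\setminus\phi(\Db)$. The operator $\Pi(\phi,g_\bullet)(\,\cdot\otimes X)$ is
$\varrho^{L_0}$ followed by a bounded operator. It is therefore of trace class, and we
define
\[
\cT(\phi;g_\bullet)(X)=\Tr\Pi(\phi,g_\bullet)(\,\cdot\otimes X)
=\sum_{m\ge0}\sum_{b\in V_m}\cC(\iota,\phi,g_\bullet)(\bar b\otimes b\otimes X).
\]
This is holomorphic in families. If the $g_i$ are disjoint discs in
$\D\setminus\phi(\Db)$, it is a bounded functional of $X$, locally uniformly, by
Proposition~\ref{sphere}.

For $\phi=qz$ we get $\Tr Y(g_1,v_1)\cdots Y(g_n,v_n)q^{L_0}$, which is unchanged by a
common rescaling of the $g_i$. By cyclicity of the trace, it is also unchanged if the
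germs centred outside some circle $|y|=r$ are multiplied by $q$. Thus
\[
\cC_\tau(g_\bullet)=q^{-c/24}\,\cT(qz;e^{g_\bullet})
\]
defines a holomorphic correlator for germs with distinct centres in $\C/\Lambda_\tau$.
It is invariant under translations and, by the M\"obius map $\iota$, under
$x\mapsto-x$. The map $v\mapsto v^\sharp=U(e^z-1)v$ is Zhu's isomorphism onto the square
bracket VOA \cite{Z}, and carries $V_n$ to $V_{[n]}$. In the notation of \cite{MT3},
\[
Z_V^{(1)}(v_1^\sharp,x_1;\dots;v_n^\sharp,x_n;\tau)
=\cC_\tau(x_1+z,\dots,x_n+z)(v_1\otimes\cdots\otimes v_n).
\]

Discs on a torus may meet every straight $a$-cycle, so we must be able to cut along
other curves.

\begin{lemma}\label{koenigs}
Let $\phi$ be a disc in $\D$, and let $k:\D\to\C$ be univalent with $k\circ\phi=qk$. Then
$\cT(\phi;g_\bullet)=q^{c/24}\cC_\tau(\log k\circ g_\bullet)$.
\end{lemma}
\pf Conjugating by an automorphism of $\D$ does not change the trace, so we may assume
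$\phi(0)=0$. We may also assume $k'(0)=1$. Then $q=\phi'(0)$, and $k$ is the Koenigs
function $\lim_jq^{-j}\phi^{\circ j}$, which depends holomorphically on $\phi$.

Replace $\phi$ by $\lambda\phi$ with $0<|\lambda|<R$, where $R>1$ is close to $1$. Let
the centres $y_i$ of the $g_i$ vary over distinct points of
$\D\setminus\lambda\phi(\Db)$. This parameter set is connected, and both sides are
holomorphic on it. So we may assume that $\phi(\Db)$ and the $y_i$ lie in
$|y|<\frac1{20}$. By Koebe's theorem, $\psi(z)=k^{-1}(z/5)$ is a disc in $\D$ whose image
contains $|y|<\frac1{20}$. Therefore
$\Pi(\phi,g_\bullet)=U(\psi)\Pi(\psi^{-1}\circ\phi,\psi^{-1}\circ g_\bullet)$. Moving
$U(\psi)$ around the trace gives $\cT(qz;5k\circ g_\bullet)$, as required. \qed

\begin{proposition}\label{torus}
If $f_1,\dots,f_n$ are disjoint discs in $\C/\Lambda_\tau$, then $\cC_\tau(f_\bullet)$
extends to a bounded functional on $H^{\otimes n}$. Its norm is locally bounded as $\tau$
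and the discs vary in families.
\end{proposition}
\pf Choose an analytic simple closed curve in the torus that avoids the discs and is
homotopic to $[0,2\pi i]$. Its exponential is a Jordan curve $\Gamma$ around $0$, and
$q\Gamma$ lies inside $\Gamma$. Lift the discs to discs $e^{f_i}$ between the two curves.
Let $k$ map $\D$ conformally onto the interior of $\Gamma$. By Lemma~\ref{koenigs},
\[
\cC_\tau(f_\bullet)=q^{-c/24}\cT\big(k^{-1}\circ(qk);\,k^{-1}\circ e^{f_\bullet}\big),
\]
which is bounded. The same $k$ serves for all nearby parameters. \qed

The last formula also shows that Lemma~\ref{compose} holds on the torus when $g$ is a
disc and the other centres lie outside $g(\Db)$.

\subsection{Genus two and higher}
Let $\mathcal S$ be a finite disjoint union of spheres and tori, and let
$\cC_{\mathcal S}$ be the product of their correlators.

\begin{theorem}\label{main}
Let $V$ be a unitary VOA. Let $f_{\pm1},\dots,f_{\pm k}$ be disjoint discs in
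$\mathcal S$, and let $g_1,\dots,g_n$ be germs with distinct centres outside the closed
discs. For each $X\in V^{\otimes n}$, the sewing series
\[
\sum_{n_1,\dots,n_k\ge0}\ \sum_{b_a\in V_{n_a}}
\cC_{\mathcal S}(f_{-1},f_1,\dots,f_{-k},f_k,g_\bullet)
(\bar b_1\otimes b_1\otimes\cdots\otimes\bar b_k\otimes b_k\otimes X)
\]
converges absolutely and locally uniformly in families. Its sum is therefore
holomorphic in the parameters.
\end{theorem}
\pf Enlarge the $f_{\pm a}$, and rescale the $g_i$ to small discs, keeping all discs
disjoint. By Propositions~\ref{sphere} and \ref{torus}, the resulting correlator is a
bounded functional, locally uniformly. The vector $\sum_{b\in V_m}\bar b\otimes b$ has
norm $(\dim V_m)^{1/2}$. So the term indexed by $(n_1,\dots,n_k)$ is at most
$C\prod_a\varrho^{2n_a}(\dim V_{n_a})^{1/2}$ in absolute value. These bounds are summable
by Theorem~\ref{pants}. \qed

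\begin{corollary}\label{maincor}
For every unitary VOA $V$, the character converges on $\mathbb H_1$. The partition
functions $Z^{(2)}_{V,\rho}$ and $Z^{(2)}_{V,\epsilon}$, and the genus $g$ Schottky
partition function, converge to holomorphic functions on all of $\mathcal D^\rho$,
$\mathcal D^\epsilon$ and $\mathfrak C_g$ respectively. So do the $n$-point functions, at
distinct points outside the sewn discs. \hfill$\square$
\end{corollary}

\begin{remark}\rm
For $V\ne\C\vac$, the constant $2$ in the condition $|w-\lambda|>2|\rho|^{1/2}$ is best
possible. Put $\chi=-\rho/w^2$, and let
\begin{equation}\label{catalan}
f(\chi)=\frac{1-\sqrt{1-4\chi}}{1+\sqrt{1-4\chi}}
\end{equation}
be the Catalan series. As a series in $\chi$, (\ref{Zrho}) has coefficients holomorphic
at $w=0$, where it equals $Z^{(1)}_V(\tau)\Tr f(\chi)^{L_0}$ \cite[Theorem 4.4]{MT3}. For
imaginary $\tau$ this tends to infinity as $\chi\uparrow\frac14$. By the maximum
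principle in $w$, the series cannot converge uniformly on a small circle $|w|=r$ for any
$|\chi|>\frac14$.
\end{remark}

\section{The Virasoro VOA}\label{S6}
Let $V^c$ be the universal Virasoro VOA of central charge $c$. We use the following
results of \cite{FF} and \cite{W}. The LiZ metric of $V^c$ is nondegenerate unless $c$
equals
\[
c_{p,p'}=1-\frac{6(p-p')^2}{pp'},\qquad p,p'\ge2\text{ coprime}.
\]
In that case its radical is an ideal $I$, generated by a primary vector $\psi$ of weight
$n=(p-1)(p'-1)$, with $I_n=\C\psi$. The zero mode $o(\psi)$ acts on a lowest weight
vector of weight $h$ by a polynomial in $h$ whose roots are the weights
\[
h_{r,s}=\frac{(pr-p's)^2-(p-p')^2}{4pp'},\qquad 1\le r<p',\quad 1\le s<p.
\]
Poles in $c$ caused by null vectors are familiar from Zamolodchikov's recursion
\cite{Za}. We show that here they destroy convergence.

\begin{theorem}\label{diverge}
There is a residual set of $c\in(-\infty,1)$ with the following property. The LiZ metric
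of $V^c$ is nondegenerate, but (\ref{Zrho}) has radius of convergence zero in $\rho$ for a
dense set of $(\tau,w)$.
\end{theorem}
\pf Let $e_i$ be the monomial basis of $V^c_n$. Its Gram matrix $\Gamma_n(c)$ is
polynomial in $c$. The coefficient of $\rho^n$ in (\ref{Zrho}) is
\[
F_n(c;\tau,w)=\sum_{i,j}(\Gamma_n(c)^{-1})_{ij}\,Z^{(1)}(e_i^\sharp,e_j^\sharp,w,\tau).
\]
Zhu's recursion \cite{Z} expresses each $2$-point function through Weierstrass functions,
Eisenstein series and derivatives of the character
$q^{-c/24}\prod_{m\ge2}(1-q^m)^{-1}$, polynomially in $c$. So these functions are
holomorphic in $(c,\tau,w)$ for $w\notin\Lambda_\tau$.

Take $c=c_{p,p'}$ and $n=(p-1)(p'-1)$. Then $\Gamma_n(c)$ has kernel $\C\psi$, so its
adjugate is a nonzero multiple of $\psi\otimes\psi$. As $\psi^\sharp=\psi$, the function
$F_n(\,\cdot\,;\tau,w)$ has a pole at $c_{p,p'}$ whenever
$Z^{(1)}(\psi,\psi,w,\tau)\ne0$.

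This $2$-point function is not identically zero. In its expansion in $e^w$ and $q$, the
coefficient of $e^{0w}q^{n-c/24}$ is the trace of $o(\psi)^2$ on $V_n^c$. Now $o(\psi)$
maps $V^c_n$ into $\C\psi$. Moreover $o(\psi)\psi\ne0$, because
$h_{r,s}\le\frac14(p-2)(p'-2)<n$. So the trace is nonzero.

Choose a countable dense set $\Xi$ of pairs $(\tau,w)$ at which none of these countably
many $2$-point functions vanishes. For $\xi\in\Xi$ and $k\ge1$, consider the set of $c<1$
such that $\det\Gamma_n(c)\ne0$ and $|F_n(c;\xi)|>n^n$ for some $n\ge k$. It is open. It
is dense, since the $c_{p,p'}$ with $(p-1)(p'-1)\ge k$ are dense in $(-\infty,1)$. The
irrational numbers that lie in all these sets form the required residual set. \qed

\section{Comparison between the $\epsilon$ and $\rho$-Formalisms}\label{S7}
In this section $M$ is the rank one Heisenberg VOA. Following \cite{MT3}, we normalize
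either partition function by setting $\widehat Z_V=Z_V^{(2)}/(Z_M^{(2)})^c$. The power is
continued from $\epsilon=0$ or $\rho=0$ using the standard logarithm of Dedekind's eta
function. The proof below is a form of the usual conformal anomaly argument (compare
\cite{FS}, \cite{G}, \cite{CC}). Theorem~\ref{main} makes it available for every unitary
$V$.

\begin{theorem}\label{compare}
Let $\tau_1\in\mathbb H_1$, $0<|\chi_0|<\frac14$ and $e^{2\pi i\tau_2}=f(\chi_0)$. There
is a holomorphic function $\Theta_V$ near $\mathrm{diag}(\tau_1,\tau_2)\in\mathbb H_2$
such that
\[
\widehat Z_{V,\epsilon}=\Theta_V\circ F^\epsilon,\qquad
\widehat Z_{V,\rho}=\Theta_V\circ F^\rho.
\]
The first identity holds near $(\tau_1,\tau_2,0)$. The second holds near
$(\tau,w,\chi)=(\tau_1,0,\chi_0)$, for the branch of $F^\rho$ with $\Omega_{22}$ near
$\tau_2$.
\end{theorem}
\pf We interpolate between the two schemes. Put
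$h_s(z)=\frac2s\,\mathrm{artanh}(sz/2)$, so that $h_0=z$, and put
$\varphi(z)=h_s(\epsilon z)$. Let $x_1,x_2$ be flat coordinates on two tori, and sew them
by $x_2=\varphi(1/x_1)$. Let $\Omega$ be the period matrix, and set
\begin{equation}\label{interp}
\cZ_V(\tau_1,\tau_2,\epsilon,s)=\sum_{n\ge0}\sum_{b\in V_n}
\cC_{\tau_1}(z)(b)\,\cC_{\tau_2}(\varphi)(\bar b).
\end{equation}
This is a power series in $\epsilon$. By Theorem~\ref{main} it is holomorphic for $|s|<2$
and small $\epsilon$. For $s=0$ it is $Z^{(2)}_{V,\epsilon}$.

\medskip\noindent\emph{The case $s=1$.} Centre the two discs of the $\rho$-formalism at
$\pm w/2$. For small $w$ they lie in a fixed disc $rz$ of the torus. Lemma~\ref{compose}
and Theorem~\ref{pants} give
\[
Z^{(2)}_{V,\rho}=\sum_v\cC_\tau(rz)(v)\sum_b
\cC\big(r/z,\ \tfrac w2+\rho^{1/2}z,\ -\tfrac w2+\rho^{1/2}z\big)
(\bar v\otimes\bar b\otimes b).
\]
After a M\"obius map, the inner sum is the trace $\cT$ attached to
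$\gamma(x)=-\frac w2+\rho/(x-\frac w2)$. Put $\epsilon=-w\sqrt{1-4\chi}$. Then $\gamma$
has multiplier $q_2=f(\chi)$ and is linearized by $k(x)=(x-\epsilon/2)/(x+\epsilon/2)$.
Moreover $-\log k(r/z)=h_1(\epsilon z/r)$. By Lemma~\ref{koenigs},
\[
Z^{(2)}_{V,\rho}=q_2^{c/24}\,\cZ_V(\tau,\tau_2,\epsilon,1).
\]
With $x_2=-\log k$, the two sewings give the same marked surface. The factor
$q_2^{c/24}$ cancels on normalization. So it suffices to prove that
$\widehat\cZ=\cZ_V/\cZ_M^c$ is a function of $\Omega$ alone.

\medskip\noindent\emph{The Ward identity.} Let $t_{V,i}(x)$ be the series (\ref{interp})
with an extra insertion $(x+z,\omega)$ on the $i$th torus. By Theorem~\ref{main}, it is
holomorphic outside a small disc about $0$, and the two regions overlap in the sewing
annulus. Directly from the definitions,
\begin{equation}\label{ward}
\begin{split}
\cC_\tau(x+z,z)(\omega\otimes v)&=\sum_jx^{-j-2}\,\cC_\tau(z)(L_jv),\\
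\oint_a\cC_\tau(x+z,z)(\omega\otimes v)\,dx&=\partial_\tau\,\cC_\tau(z)(v).
\end{split}
\end{equation}
We have $\sum_bL_jb\otimes\bar b=\sum_bb\otimes L_{-j}\bar b$. Also
$U(\phi)\omega=\phi'(0)^2\omega+\frac c{12}\{\phi,z\}|_{z=0}\vac$, where $\{\ ,\ \}$ is
the Schwarzian derivative. Comparing Laurent coefficients on the annulus therefore gives
\[
t_{V,1}\,dx_1^2=t_{V,2}\,dx_2^2+\tfrac c{12}\{x_2,x_1\}\,\cZ_V\,dx_1^2.
\]
Hence the expressions $Q_i\,dx_i^2$, where
$Q_i=\cZ_M^{-c}(t_{V,i}-c\,t_{M,i}\cZ_V/\cZ_M)$, define a holomorphic quadratic
differential $Q$ on the sewn surface.

Write a variation of $\varphi$ as $d\varphi=\xi\circ\varphi$, with
$\xi=\sum_{j\ge0}\xi_jz^{j+1}$. Then $dU(\varphi)=\sum_j\xi_jL_jU(\varphi)$. So
(\ref{ward}) gives $d\widehat\cZ=\ell(Q)$, where
\[
\ell(Q)=\sum_{i=1}^2d\tau_i\oint_{a_i}Q_i\,dx_i+\frac1{2\pi i}\oint\xi\,Q_2\,dx_2
\]
and the last contour lies in the sewing annulus. Let $\nu_1,\nu_2$ be the holomorphic
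differentials with $\oint_{a_i}\nu_j=2\pi i\delta_{ij}$. Rauch's variational formula
\cite{R} reads $2\pi i\,d\Omega_{ij}=\ell(\nu_i\nu_j)$. In genus two the products
$\nu_i\nu_j$ span the holomorphic quadratic differentials. Thus, for $\epsilon\ne0$,
$d\widehat\cZ$ is a linear combination of the $d\Omega_{ij}$.

Finally, $\Omega_{ii}=\tau_i+O(\epsilon^2)$ and
$2\pi i\Omega_{12}=-\epsilon+O(\epsilon^2)$ by \cite{Y}. So $(\Omega,s)$ are coordinates
near $\epsilon=0$, uniformly for $s\in[0,1]$. In these coordinates
$\partial_s\widehat\cZ=0$, which proves the theorem. \qed

\section{Tangent Discs and Conformal Nets}\label{S8}
We now allow one disc to touch the unit circle.

\begin{theorem}\label{tangent}
For every $u\in V$, the map $v\mapsto Y(3^{-L_0}v,\frac23)u$ extends to a bounded operator
on $H$.
\end{theorem}
\pf Put $W_a=\{\re z>a\}$ and $B=\{|z|<\frac14\}$. For $b\in V$, let $\bb$ be the
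insertion $(z/4,b)$. Let $\mathcal X_N$ be the set of nonzero insertions $\bv=(f,v)$ with
$v\in V_{\le N}$ and real centre $f(0)\ge4$. Define
\[
\mathcal E_N=\sup\Big\{\frac{\|\bb\bv\|_{W_{-1}}}{\|b\|\,\|\bv\|_{W_1}}:\
0\ne b\in V,\ \bv\in\mathcal X_N\Big\}.
\]
The map $2z/(1-z)$ sends $\D$ to $W_{-1}$ and fixes $0$. It sends the disc $(z+2)/3$ to
$W_1$, with centre $4$. So it suffices to bound $\mathcal E_N$ independently of $N$.

\medskip\noindent\emph{Each $\mathcal E_N$ is finite.} We may write
$\bv=(1+(p-1)\kappa,v)$ with $p\ge4$, and then $\|\bv\|_{W_1}=\|v\|$. Reflect in
$\partial W_{-1}$. By (\ref{RP}),
\[
\|\bb\bv\|^2_{W_{-1}}\le\|\bb\bb^*\|_{\{|z+1|<2\}}\,\|\bv\bv^*\|_{\{|z+1|>2\}}.
\]
The first factor is at most $C\|b\|^2$, by Theorem~\ref{pants}. In the second, apply
$z\mapsto(z+1)/(p-1)$ and put $y=2/(p-1)\le\frac23$. The germs become $\pm(y+\kappa)$, and
the round disc becomes $\{|z|>y\}$. By (\ref{mono}), the norm there is at most the norm in
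$\{|z|>\frac23\}$. The latter is continuous in $y\in[0,\frac23]$ and $v\in V_{\le N}$, so
it is at most $C_N\|v\|^2$.

\medskip\noindent\emph{A conformal map.} For $\delta>0$ put
\[
F(z)=\frac z4+\frac12-\frac\delta{z+\delta}.
\]
If $z_1\ne z_2$ and $F(z_1)=F(z_2)$, then $(z_1+\delta)(z_2+\delta)=-4\delta$. This is
impossible in $W_{-\delta}$. As $F$ has a simple pole at $\infty$, it is univalent near the
closure of $W_0$ in $\widehat\C$. Let $G$ be its inverse.

Clearly $F(W_0)\subset W_{-1}$. On $\re z=1$ we have $\re F\le\frac34$, so $G$ maps $W_1$
into $W_1$, and it is univalent near the closure of $W_1$. Also $G$ maps $[4,\infty)$ into
itself, so it preserves $\mathcal X_N$.

As $\delta\to0$, the function $F(\delta\zeta)$ tends locally uniformly to
$\frac12-1/(1+\zeta)$, which maps $W_0$ conformally onto $\{|z|<\frac12\}$. We may
therefore fix $\delta$ so that $G(\overline B)\subset W_0\cap B$.

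\medskip\noindent\emph{The uniform bound.} Now reflect in $\partial W_0$. By (\ref{mono})
for $F$, and by (\ref{RP}),
\[
\|\bb\bv\|_{W_{-1}}^2\le C_1\,\cC\big((G\bb)(G\bb)^*(G\bv)(G\bv)^*\big).
\]
The disc $G(z/4)$ and its mirror image are disjoint discs in $B$. By Lemma~\ref{compose}
and Theorem~\ref{pants}, we may replace $(G\bb)(G\bb)^*$ by a single insertion
$\bb'=(z/4,b')$, where $b'\in H$ and $\|b'\|\le C_2\|b\|^2$. The correlator is then the
limit over truncations of $b'$ to finite weight. For each truncation, (\ref{RP}) with
$W=W_{-1}$ gives
\[
\big|\cC\big(\bb'(G\bv)(G\bv)^*\big)\big|
\le\|\bb'(G\bv)\|_{W_{-1}}\|G\bv\|_{W_1}
\le\mathcal E_N\|b'\|\,\|G\bv\|_{W_1}^2.
\]
By (\ref{mono}) for $G$, we have $\|G\bv\|^2_{W_1}\le C_3\|\bv\|^2_{W_1}$. Hence
$\mathcal E_N^2\le C_1C_2C_3\,\mathcal E_N$, with constants independent of $N$. Since
$\mathcal E_N$ is finite, $\mathcal E_N\le C_1C_2C_3$. \qed

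A unitary VOA is \emph{strongly local} \cite{CKLW} if it satisfies polynomial energy bounds
and its smeared vertex operators in disjoint intervals generate commuting von Neumann
algebras. Henriques and Tener \cite[Theorem 5.11]{HT4} prove that three conditions on a
unitary VOA are equivalent: it is strongly local; it comes from a conformal net; it
satisfies the conclusion of Theorem~\ref{tangent}. We thus obtain Conjecture 8.18 of
\cite{CKLW}.

\begin{corollary}\label{nets}
Every unitary VOA with $V_0=\C\vac$ is strongly local and comes from a conformal net.
\hfill$\square$
\end{corollary}

\section{Final Remarks}\label{S9}
Corollary~\ref{nets} is the only result here that depends on \cite{HT4}. In particular, the
proof of Theorem~\ref{main} makes no use of conformal nets.

Three questions remain. Theorem~\ref{compare} shows that the two normalized partition
functions are analytic continuations of a single germ. We have not proved that this germ
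extends to the whole of Teichm\"uller space, although we expect it to. Secondly, only the
vacuum module propagates through our handles. Other unitary modules would require estimates
for intertwining operators. Finally, Theorem~\ref{diverge} leaves open the behaviour of the
Virasoro VOA at nonreal $c$, and at real $c<1$ that are badly approximated by the values
$c_{p,p'}$.

\end{document}
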